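\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide,esint}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Base}{\T_d^*}
\newcommand{\Hf}{\mathcal{H}_{\mathrm f}}
\newcommand{\Un}{\mathcal{U}(m)}
\newcommand{\un}{\mathfrak{u}(m)}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
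\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ad}{ad}

\title[Sharp decay of maximally localized Wannier functions]
{Berry connections, Marzari-Vanderbilt conjectures and the sharp decay of maximally localized Wannier functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an isolated family of $m$ Bloch bands of a periodic Schr\"odinger operator in $\R^d$, we determine for all $d$ and $m$ what decay is guaranteed for the minimizers of the Marzari-Vanderbilt functional. Minimizers always exist, and their mass outside a ball of radius $R$ is $O(R^{-4})$. For $d\le3$ they decay exponentially, with a rate common to all minimizers. These results are optimal when $m\ge2$. For $d\ge4$ we construct smooth potentials for which every minimizer has tail of exact order $R^{-4}$, although exponentially localized Wannier functions exist. For $d\ge2$ we construct smooth potentials for which the decay rate of the minimizers is an arbitrarily small fraction of that of the band projector. This disproves the strong conjecture of Marzari and Vanderbilt.
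\end{abstract}
\maketitle

{\small\tableofcontents}

\section{Introduction}

In the one-electron description of a crystal, the Hamiltonian is
\begin{equation}\label{H}
H=-\Delta+V_\Gamma\qquad\text{in }L^2(\R^d),
\end{equation}
where $V_\Gamma$ is real and periodic under a lattice $\Gamma$. A family of $m$ Bloch bands that does not touch the remaining ones determines an invariant subspace of $H$. Composite Wannier functions are $m$ functions whose lattice translates form an orthonormal basis of this subspace. They are far from unique, and their usefulness depends on how fast they decay.

An exponentially decaying choice is known to be possible for a single band, by the work of Kohn, des Cloizeaux and Nenciu \cite{Ko,Cl,Ne}, and for any number of bands if $d\le3$ \cite{Pa,BPCM}. For $d=4$ the second Chern number is a possible obstruction, see \cite{MR}. For magnetic operators, which we do not consider, there are obstructions already for $d=2,3$, and the best algebraic decay is studied in \cite{MPPT,BTY}.

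The Wannier functions used in computations are those of least total variance. They were introduced by Marzari and Vanderbilt \cite{MaVa} and are called \emph{maximally localized}. Minimizing a second moment gives no direct control on the tails, and two conjectures about the tails are stated in \cite[Section V]{MaVa}. According to the \emph{weak conjecture}, the minimizers decay exponentially. According to the \emph{strong conjecture}, they do so at the same rate as the band projector.

Cornean, Nenciu and Nenciu \cite{CNN} proved the strong conjecture for one-dimensional and quasi one-dimensional systems. Panati and Pisante \cite[Theorem 6.1]{PP} proved the existence of minimizers and the weak conjecture for $m=1$, for $d\le2$, and for $d=3$ with $m\le3$. After that theorem they conjectured that the rate does not depend on the minimizer, and that it can be any number smaller than the width $\alpha$ of the strip in which the Bloch projector is analytic. Their restriction $m\le3$ comes from a Liouville theorem for harmonic cones $\R^3\to\Un$. Krantz has recently proved such a theorem for all special unitary groups \cite{Kr1}, and then for all compact Lie groups \cite{Kr2}. The weak conjecture for $d=3$ and all $m$ thus follows by inserting his result into \cite{PP}, and we do not count it as new. To our knowledge, the strong conjecture for composite bands in dimension $d\ge2$, and the behaviour of minimizers for $d\ge4$, have remained open.

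In this paper we settle both questions. We show that minimizers exist for all $d$ and $m$, whether or not the Bloch bundle is trivial, and that their mass outside a ball of radius $R$ is at most $CR^{-4}$. For $d\le3$ we obtain an exponential bound that is uniform over all minimizers, which confirms the first half of the conjecture in \cite{PP} (Theorem \ref{main}). We then show that the strong conjecture, and with it the second half of the conjecture in \cite{PP}, is false for every $d\ge2$ and $m\ge2$. We also show that the tail $R^{-4}$ does occur for every $d\ge4$ and $m\ge2$, even with a trivial Bloch bundle (Theorem \ref{sharp}). The counterexamples are operators of the form \eqref{H} with smooth potentials. The resulting picture is as follows.

\begin{center}
\smallskip
\begin{tabular}{l|l}
 & decay of the minimizers\\ \hline
$d=1$ or $m=1$ & exponential, at the rate of the projector\\
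$d\in\{2,3\}$, $m\ge2$ & exponential, but possibly much slower than the projector\\
$d\ge4$, $m\ge2$ & tail mass $O(R^{-4})$, and in general no better
\end{tabular}
\smallskip
\end{center}

As in \cite{PP}, we regard the functional as a perturbed Dirichlet energy for maps into $\Un$. For the upper bounds we lift a minimizer to a stationary harmonic map on the frame bundle and apply the quantitative stratification theorem of Naber and Valtorta \cite{NV}. The closest earlier result of this type is Wang's weak $L^4$ estimate for Coulomb gauges of $\mathcal{SU}(2)$-bundles over four-manifolds \cite{Wa}. The Liouville theorem is needed here, and the Appendix contains a short proof of it, different from that of \cite{Kr2}.

For the counterexamples we first prove that every time-reversal symmetric connection given by trigonometric polynomials is a limit, on arbitrarily wide complex strips, of Berry connections of operators \eqref{H}. It then suffices to find model connections whose minimizing gauges have a singularity that survives perturbation. For $d\ge4$ this is a real singularity, protected by $\pi_3(\Un)=\Z$. For $d\ge2$ we write down an entire connection whose minimizing gauge has a complex pole, and we detect the pole in nearby problems by solving the Euler-Lagrange equations along a contour around it.

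\section{Wannier functions and Bloch bundles}

We use the setting of \cite[Section 2]{PP}, where the facts recalled in this section can be found. Let $\Gamma^*$ be the dual lattice, let $Y$ and $Y^*$ be the centered unit cells, and let $\Base=\R^d/\Gamma^*$ and $\Hf=L^2(\R^d/\Gamma)$. We assume $V_\Gamma\in L^2_{\rm loc}$ if $d\le3$, and $V_\Gamma\in L^p_{\rm loc}$ with $p>d/2$ if $d\ge4$. The symbol $\fint$ without a domain denotes the average over $Y^*$. Matrices and finite rank operators carry the Hilbert-Schmidt norm $|\cdot|$ and the scalar product $\re\tr X^*X'$.

A function $\ph$ with values in $\Hf$ is \emph{equivariant} if $\ph(k+\lambda)=e^{-i\lambda\cdot y}\ph(k)$ for $\lambda\in\Gamma^*$. The Bloch-Floquet transform
\[
w\longmapsto\ph(k,y)=\sum_{\gamma\in\Gamma}e^{-ik\cdot(y+\gamma)}w(y+\gamma)
\]
is unitary from $L^2(\R^d)$ onto the equivariant functions, normed by $(\fint\|\ph(k)\|^2)^{1/2}$. It sends $x_jw$ to $i\de_j\ph$ and $e^{-ih\cdot x}w$ to $\ph(\cdot+h)$, and it decomposes $H$ into the operators $H(k)=(-i\nabla+k)^2+V_\Gamma$ on $\Hf$.

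An \emph{isolated family of $m$ bands} consists of $m$ consecutive eigenvalues of $H(k)$ whose distance from the other eigenvalues has a positive lower bound independent of $k$. Its spectral projector $P(k)$ extends holomorphically to a strip
\[
\Omega_\alpha=\{\kappa\in\C^d:\ |\im\kappa_j|<\alpha\text{ for all }j\},\qquad\alpha>0 .
\]
The spaces $\Ran P(k)$ form the \emph{Bloch bundle} over $\Base$. Complex conjugation maps $\Ran P(k)$ onto $\Ran P(-k)$. For operator-valued holomorphic functions we write $X^\sharp(\kappa)=X(\bar\kappa)^*$, so that $P^\sharp=P$.

\begin{definition}
A \textbf{Bloch frame} is a measurable equivariant family of maps $\ph(k):\C^m\to\Hf$ with $\ph^*\ph=1$ and $\ph\ph^*=P$ almost everywhere. The inverse transforms $w=(w_1,\dots,w_m)$ of its columns are the corresponding \textbf{composite Wannier functions}. The \textbf{Berry connection} of a frame $\chi$ is $A_j=\chi^*\de_j\chi\in\un$.
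\end{definition}

Real-analytic frames exist on small balls. If $d\le3$ or $m=1$, the Bloch bundle is trivial, its extension to $\Omega_\alpha/\Gamma^*$ is holomorphically trivial, and there is a global real-analytic frame \cite{Pa}.

We need the Paley-Wiener correspondence in two directions. If $\ph$ is holomorphic in $\Omega_\alpha$ and $\beta<\alpha$, then
\begin{equation}\label{PW}
\|e^{\beta|x|}w\|_{L^2}\le2^d\sup_{\Omega_\beta}|\ph| .
\end{equation}
Conversely, if $e^{\beta|x|}w\in L^2$, the series defining $\ph$ converges to a holomorphic function in $\Omega_{\beta/\sqrt d}$.

\section{The Marzari-Vanderbilt localization functional}

The functional of \cite{MaVa} is the total variance
\[
F_{MV}(w)=\sum_{a=1}^m\min_{c_a\in\R^d}\int_{\R^d}|x-c_a|^2|w_a(x)|^2\,dx .
\]
The optimal $c_a$ are the \emph{centers}. A system of composite Wannier functions is \emph{maximally localized} if it minimizes $F_{MV}$ and the minimum is finite. It is convenient to treat the centers as independent variables, encoded in the matrices $G_j=-i\diag(c_{1,j},\dots,c_{m,j})$. Then
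\begin{equation}\label{pair}
\sum_a\int|x-c_a|^2|w_a|^2\,dx=\sum_j\fint|\de_j\ph-\ph G_j|^2 ,
\end{equation}
and we minimize over pairs $(\ph,G)$ with $\ph$ of class $W^{1,2}_{\rm loc}$. Permuting the $w_a$, multiplying them by phases and translating them separately by lattice vectors does not change $F_{MV}$. We call these operations the \emph{trivial symmetries}. They multiply $\ph$ on the right by a permutation matrix and by $\diag(e^{i(\theta_a+k\cdot\gamma_a)})$, and they allow us to take all $c_a\in Y$.

Let $\chi$ be a smooth local frame with connection $A$, and write $\ph=\chi U$ with $U(k)\in\Un$. Splitting along $P$ and $1-P$ gives
\begin{equation}\label{split}
|\de_j\ph-\ph G_j|^2=|\de_jU+A_jU-UG_j|^2+|(1-P)\de_jP|^2 .
\end{equation}
The last term does not depend on $(\ph,G)$. If $\chi$ is global, the problem is therefore to minimize
\[
E_A(U,G)=\sum_j\fint|\de_jU+A_jU-UG_j|^2=\sum_j\fint|A^U_j-G_j|^2,\qquad A_j^U=U^{-1}(\de_jU+A_jU),
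\]
over $G$ and $U\in W^{1,2}(\Base;\Un)$. Note that $E_A(UU',G)=E_{A^U}(U',G)$.

\subsection{Existence of minimizers}

In \cite[Section 3]{PP} existence is derived from the assumption that some frame of class $W^{1,2}$ exists. We show that this assumption always holds, using the retraction onto a skeleton that is familiar from the theory of Sobolev maps \cite{HL}.

\begin{proposition}\label{existence}
Every isolated family of bands of \eqref{H} has a maximally localized system.
\end{proposition}

\begin{proof}
We first construct a frame of class $W^{1,2}$, and we may assume $d\ge4$. The map $k\mapsto-k$ pulls the Bloch bundle back to its conjugate, and it acts as the identity on the torsion-free group $H^2(\Base;\Z)$. Hence the first Chern class vanishes, and the bundle is trivial over the $2$-skeleton of any cell decomposition.

Choose linear coordinates in which $Y^*=[-1,1]^d$. Let $\mathcal K$ be the $2$-skeleton of the tiling by translates of $Y^*$, and let $\chi$ be a smooth equivariant frame near $\mathcal K$. For $k\in Y^*$ let $s(k)$ be the third smallest of the numbers $|k_j|$. Where $s>0$, put
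\[
\pi(k)_j=\max\{-1,\min\{1,k_j/s(k)\}\},
\]
and extend by $\pi(k+\lambda)=\pi(k)+\lambda$. The definitions agree on common faces, and $\pi$ takes values in $\mathcal K$. It is locally Lipschitz outside a union of planes of codimension three, with $|\nabla\pi|\le C/s\in L^2(Y^*)$. Let $\mathcal T(k,k')$ be parallel transport in the Bloch bundle along the segment from $k'$ to $k$. It is smooth in $(k,k')$, so $\mathcal T(k,\pi(k))\chi(\pi(k))$ is a Bloch frame of class $W^{1,2}_{\rm loc}$.

Now take a minimizing sequence for \eqref{pair} with centers in $Y$, and cover $\Base$ by finitely many balls carrying smooth frames. By \eqref{split}, the matrices $U$ are bounded in $W^{1,2}$ on each ball. Along a subsequence they converge weakly and almost everywhere, and the centers converge. The limit defines a Bloch frame, which is a minimizer by lower semicontinuity.
\end{proof}

\subsection{The Euler-Lagrange equations}

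Replacing $U$ by $Ue^{t\xi}$, with $\xi$ smooth and $\un$-valued, changes $A^U_j$ at first order by $\de_j\xi+[A_j^U,\xi]$. Hence a minimizer of $E_A$ satisfies
\begin{equation}\label{EL}
\sum_j\big(\de_jA_j^U+[G_j,A^U_j]\big)=0,\qquad G_j=\diag\fint A_j^U ,
\end{equation}
where $\diag$ denotes the diagonal part. Expanding the first equation gives
\begin{equation}\label{semilinear}
\Delta U=\cF(U,U^{-1},\nabla U,A,\nabla A,G),
\end{equation}
where $\cF$ is a fixed noncommutative polynomial.

\section{Regularity of minimizers}

Let $A$ be a smooth connection on a ball. A $\Un$-valued map $u$ of class $W^{1,2}$ is called \emph{$A$-minimizing} if it minimizes $\int|\nabla u+Au|^2$ with respect to compactly supported changes. Suppose that $(\ph,G)$ minimizes \eqref{pair} and that $\chi$ is a smooth frame, with connection $A$, on a ball that embeds in $\Base$. Then by \eqref{split}
\begin{equation}\label{localgauge}
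u=\chi^*\ph\,e^{-k\cdot G},\qquad k\cdot G=\textstyle\sum_jk_jG_j ,
\end{equation}
is $A$-minimizing.

\subsection{The size of the singular set}

In this subsection $d\ge3$. Lower dimensions are included by adding dummy variables, which preserves minimality by Fubini's theorem. Let $A$ be smooth on $\overline{B_2}\subset\R^d$, and let $u$ be $A$-minimizing in $B_2$ with $\int_{B_2}|\nabla u|^2\le\Lambda$. We use three standard facts from the theory of Schoen and Uhlenbeck \cite{SU1}, which allows lower order terms of the present kind. The third follows from the lemma of Luckhaus \cite{Lu}. See also \cite[Section 4.2]{PP}.

\begin{itemize}
\item[(R1)] For $k\in B_1$ and $r\le\frac12$ one has $r^{2-d}\int_{B_r(k)}|\nabla u|^2\le C(A,\Lambda)$.
\item[(R2)] There are $\eps_0,r_0>0$ such that, if $B_r(k)\subset B_2$, $r\le r_0$ and $r^{2-d}\int_{B_r(k)}|\nabla u|^2\le\eps_0$, then $u$ is smooth in $B_{r/2}(k)$, with $|\nabla^lu|\le C_lr^{-l}$ for all $l$. Each constant depends only on $d$, $m$ and bounds for finitely many derivatives of $A$.
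\item[(R3)] If $v_i$ are $A^i$-minimizing in a fixed ball with bounded energies, and $A^i\to0$ uniformly, then a subsequence converges strongly in $W^{1,2}_{\rm loc}$ to a local minimizer of the Dirichlet integral.
\end{itemize}

A map on $\R^n$ is \emph{$l$-symmetric} if it is homogeneous of degree zero and invariant under the translations of an $l$-dimensional subspace. For a map $f$ on a Riemannian manifold, a ball $B_s(p)$ is \emph{$(l,\eps)$-symmetric} if, in normal coordinates at $p$, one has $\fint_{B_s(p)}|f-\tilde f|^2<\eps$ for some $l$-symmetric $\tilde f$.

\begin{theorem}[{\cite[Theorem 1.3]{NV}}]\label{NV}
Let $f:B_2(p)\subset M^n\to N$ be a stationary harmonic map into a closed manifold. Let $S^l_{\eps,r}$ be the set of $q\in B_1(p)$ such that no ball $B_s(q)$ with $r\le s<1$ is $(l+1,\eps)$-symmetric. Then the $r$-neighborhood of $S^l_{\eps,r}$ has volume at most $Cr^{n-l}$. The constant depends only on $n$, $N$, $\eps$, and bounds for the energy of $f$ and for the curvature and injectivity radius of $M$ on $B_2(p)$.
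\end{theorem}

For $k\in B_1$, let $r_u(k)$ be the supremum of the $r\le\frac12$ such that $u$ is smooth in $B_r(k)$ and $r^l|\nabla^lu|\le1$ there for $l=1,2,3$. We set $r_u(k)=0$ if there is no such $r$.

\begin{proposition}\label{volume}
For $0<r\le1$, the $r$-neighborhood of $Z_r=\{k\in B_1:r_u(k)<r\}$ has measure at most $C(A,\Lambda)r^4$. In particular, if $d=3$ then $r_u\ge c(A,\Lambda)>0$ on $B_1$.
\end{proposition}

\begin{proof}
\emph{Step 1: a stationary harmonic map.} Give $M=B_2\times\Un$, of dimension $n=d+m^2$, the Kaluza-Klein metric $|dk|^2+|dg+\sum_jA_jg\,dk_j|^2$. The projection to $B_2$ is a Riemannian submersion, the volume is the product measure, and $\Un$ acts isometrically by $(k,g)\mapsto(k,gh)$. Set $f(k,g)=g^{-1}u(k)$. The horizontal lift of $\de_j$ is $(\de_j,-A_jg)$, so
\[
|df|^2=|\nabla u+Au|^2+m^2 .
\]
Thus $f$ minimizes the energy among maps satisfying $f(k,gh)=h^{-1}f(k,g)$.

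The form $f^{-1}df$ and the stress-energy tensor of $f$ are invariant under the action. The first variation of the energy along $fe^{t\xi}$, or along the flow of a compactly supported vector field on $M$, is therefore unchanged when $\xi$, or the vector field, is averaged over the group. The averaged variations preserve the symmetry of $f$, so their first variations vanish. Hence $f$ is a stationary harmonic map.

\emph{Step 2: symmetric balls are regular.} We claim that there is $\eps=\eps(A,\Lambda)>0$ such that $r_u(k)\ge\eps s$ whenever $k\in B_1$, $s\le\eps$, and some ball $B_s((k,g))$ is $(n-3,\eps)$-symmetric. The argument follows \cite{ChN}.

Suppose the claim fails for $\eps_i\to0$ and some $u_i$, $s_i$ and $p_i=(k_i,g_i)$. By (R1) and (R3), along a subsequence $g_i\to g$, and the maps $u_i(k_i+s_i\,\cdot)$ converge in $W^{1,2}_{\rm loc}(\R^d)$ to a local minimizer $v$ of the Dirichlet integral. Identify $T_{p_i}M$ with $\R^d\times\un$ by the splitting into horizontal and vertical vectors. Then $f_i(\exp_{p_i}(s_i(y,\xi)))\to g^{-1}v(y)$ in $L^2_{\rm loc}$, and this limit agrees on the unit ball with an $(n-3)$-symmetric map.

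It follows that on $B_1$ the map $v$ is homogeneous of degree zero and, after a rotation, depends on at most three variables. Its cross-section is a homogeneous local minimizer on $\R^3$, by the dimension reduction lemma of \cite[Section 5]{SU1}. By Proposition \ref{liouville} it is constant. Strong convergence and (R2) now give $r_{u_i}(k_i)\ge cs_i$ for large $i$, a contradiction.

\emph{Step 3: conclusion.} We may take $\eps$ as small as we like. Let $r<\eps$. By Step 2, no ball of radius $s\in[r,\eps)$ centered in $Z_{\eps r}\times\Un$ is $(n-3,\eps)$-symmetric. Cover $B_1\times\Un$ by finitely many balls of radius $\eps$, rescale them to unit size, and apply Theorem \ref{NV} with $l=n-4$. The $r$-neighborhood of $Z_{\eps r}\times\Un$ then has volume at most $Cr^4$. This neighborhood is the product of $\Un$ with the $r$-neighborhood of $Z_{\eps r}$, and the first assertion follows. If $d=3$ and $Z_r\ne\emptyset$, it gives $r^3\le Cr^4$, which bounds $r$ from below.
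\end{proof}

\subsection{Analytic regularity}

We write $U(k)=\sum_{\gamma\in\Gamma}\hat U(\gamma)e^{ik\cdot\gamma}$ for Fourier series on $\Base$.

\begin{proposition}\label{analytic}
Let $d\le3$. There are $\alpha_0,C>0$ such that every minimizing frame with centers in $Y$ extends holomorphically to $\Omega_{\alpha_0}$ and is bounded there by $C$.
\end{proposition}

\begin{proof}
Fix a global real-analytic frame $\chi$ and write $\ph=\chi U$. All constants below are independent of the minimizer. The matrices $G_j$ and the norm $\|\nabla U\|_{L^2}$ are bounded. Applying Proposition \ref{volume} and (R2) to \eqref{localgauge} on a finite cover, we find that $U$ is bounded in every $C^l$. For $N\ge1$ and $\delta\ge0$ put
\[
\omega(\gamma)=e^{\delta\min(|\gamma|,N)},\qquad y(\delta)=\sum_\gamma\omega(\gamma)(1+|\gamma|)|\hat U(\gamma)| .
\]
Then $y$ is finite and continuous, and $y(0)\le y_0$ for a constant $y_0$.

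The weight $\omega$ is even and submultiplicative, $U^{-1}=U^*$, and $A$ is analytic. So there are $\delta_0,C,p>0$, independent of $N$, such that the right-hand side of \eqref{semilinear} satisfies $\sum\omega(\gamma)|\hat\cF(\gamma)|\le C(1+y(\delta))^p$ for $\delta\le\delta_0$. Using \eqref{semilinear} for the modes with $|\gamma|>T\ge1$, we get
\[
y(\delta)\le e^{\delta T}y_0+\frac{2C}{T}(1+y(\delta))^p .
\]
Choose $T$ with $2C(1+4y_0)^p\le Ty_0$, and let $\delta_1=\min(\delta_0,T^{-1}\log2)$. On $[0,\delta_1]$ the inequality $y\le4y_0$ implies $y\le3y_0$. By continuity $y(\delta_1)\le3y_0$. Letting $N\to\infty$ shows that $U$ is holomorphic and bounded by $3y_0$ in $\Omega_{\delta_1/\sqrt d}$. The fixed frame $\chi$ is also holomorphic and bounded in a strip.
\end{proof}

If $d=1$ or $m=1$ the problem is linear and no analyticity is lost. The first case is contained in \cite{CNN}, and the second rests on the reduction to a Poisson equation in \cite{MaVa,PP}. We include the proofs to complete the picture.

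\begin{proposition}\label{linear}
Let $d=1$ or $m=1$. If $P$ is holomorphic in $\Omega_\alpha$, then so is every minimizing frame.
\end{proposition}

\begin{proof}
Let $d=1$. Diagonalizing the monodromy of $U'+AU=0$ produces a pair with $E_A(U,G)=0$. Every minimizer therefore satisfies $P(\ph'-\ph G)=0$, that is, $\ph'=P'\ph+\ph G$. This is a linear differential equation with coefficients holomorphic in $\Omega_\alpha$.

Let $m=1$, and let $s$ be a nowhere vanishing equivariant holomorphic section of $\Ran P$ over $\Omega_\alpha$. Since $s^\sharp P=s^\sharp\ne0$, the periodic function $s^\sharp s$ has no zeros, and it is positive on $\R^d$. Thus $\chi=s(s^\sharp s)^{-1/2}$ is a frame holomorphic in $\Omega_\alpha$. For a minimizer $\chi U$, the field $\bar U\nabla U\in L^2$ is curl-free, and by \eqref{EL} its divergence is $-\dive A$. For $\gamma\ne0$ its Fourier coefficients are therefore bounded by $|\hat A(\gamma)|$. So it extends holomorphically to $\Omega_\alpha$, and by integration so does $U$.
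\end{proof}

\section{Schr\"odinger operators with prescribed Berry connection}

In this section and the next, $d\ge2$ and $\Gamma=\Z^d$. A connection $A$ is called \emph{admissible} if each $iA_j$ is a Hermitian $m\times m$ trigonometric polynomial whose Fourier coefficients are real matrices. The reality condition expresses time-reversal symmetry.

\begin{theorem}\label{realization}
Let $A$ be admissible. There are real potentials $V_n\in C^\infty(\R^d/\Z^d)$, and isolated families of $m$ bands of $-\Delta+V_n$ with Bloch frames $\chi_n$ holomorphic in $\Omega_n$, such that $\chi_n^\sharp\nabla\chi_n\to A$ uniformly on every strip.
\end{theorem}

We fix $\alpha$ and make a finite chain of approximations on $\overline{\Omega_\alpha}$. Each one involves holomorphic families of operators $\cL(\kappa)$ with $\cL^\sharp=\cL$, which are covariant under $\Gamma^*$ in the same way as $H(\kappa)$. By covariance, uniform estimates need only be checked for $\kappa$ in a compact set.

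We say that $\cL$ \emph{carries} the connection $A'$ if two conditions hold. First, the circle $|z|=\frac12$ lies in the resolvent set of $\cL(\kappa)$ for $\kappa\in\overline{\Omega_\alpha}$. Second, the Riesz projector of this circle is $\chi\chi^\sharp$, where $\chi$ is equivariant and holomorphic near $\overline{\Omega_\alpha}$, $\chi^\sharp\chi=1_{\C^m}$, and $\chi^\sharp\nabla\chi=A'$. Approximation of connections always refers to locally uniform convergence in $\Omega_\alpha$.

\begin{lemma}\label{stability}
Suppose that $\cL$ carries $A'$. Let $J(\kappa)$ be an entire family of bounded operators that preserves equivariance and satisfies $J^\sharp J=1$ and $J^\sharp\nabla J=0$. Assume that
\begin{equation}\label{resconv}
(\cL_n(\kappa)-z)^{-1}\longrightarrow J(\kappa)(\cL(\kappa)-z)^{-1}J^\sharp(\kappa)
\end{equation}
in norm, uniformly on $\overline{\Omega_\alpha}$, either for one fixed $z=z_0$ or uniformly for $|z|=\frac12$. Then for large $n$ the family $\cL_n$ carries a connection $A^n$, and $A^n\to A'$.
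\end{lemma}

\begin{proof}
The first alternative implies the second, by the identity $(\cL_n-z)^{-1}=R_n(1-(z-z_0)R_n)^{-1}$ with $R_n=(\cL_n-z_0)^{-1}$. The frame $\tilde\chi=J\chi$ has connection $A'$. The Riesz projectors $P_n=P_n^\sharp$ converge uniformly to $\tilde\chi\tilde\chi^\sharp$, so they eventually have rank $m$. Then
\[
\chi_n=P_n\tilde\chi\,(\tilde\chi^\sharp P_n\tilde\chi)^{-1/2}
\]
satisfies $\chi_n^\sharp\chi_n=1$ and $\chi_n\chi_n^\sharp=P_n$, and it converges uniformly to $\tilde\chi$. Cauchy's estimates give $A^n\to A'$.
\end{proof}

\subsection{Tight-binding operators}

A \emph{lattice operator} is a real symmetric, periodic, finite range matrix $K=(K_{xy})$ indexed by a discrete periodic set $S\subset\R^d$. Its fibers $K(\kappa)=e^{-i\kappa\cdot x}Ke^{i\kappa\cdot x}$ act on $\ell^2(S/\Z^d)$. Its \emph{edges} are the pairs $x\ne y$ with $K_{xy}\ne0$. We call $K$ \emph{embedded} if all its edges have negative entries and, drawn as straight segments, meet each other and $S$ only at their endpoints.

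The next lemma is a variant of the construction of Narasimhan and Ramanan \cite{NR}.

\begin{lemma}\label{NRlemma}
Every admissible $A$ is a limit of connections carried by lattice operators.
\end{lemma}

\begin{proof}
For a large integer $\nu$, let $\chi_0$ be the $2dm\times m$ matrix obtained by stacking the blocks
\[
(2d)^{-1/2}\,e^{\mp i\nu\kappa_j}\Big(1\pm\frac d\nu\,iA_j(\kappa)\Big)^{1/2},\qquad j=1,\dots,d .
\]
The roots are defined on $\Omega_{\alpha+1}$ by the binomial series. The function $\chi_0$ is periodic with real Fourier coefficients, and direct computation gives $\chi_0^\sharp\chi_0=1$ and $\chi_0^\sharp\de_j\chi_0=A_j+O(1/\nu)$. Hence $1-\chi_0\chi_0^\sharp$ carries a connection close to $A$. By Lemma \ref{stability}, so does a sufficiently long truncation $\sum_{|\gamma|\le N}h_\gamma e^{i\kappa\cdot\gamma}$ of its Fourier series. Let $\chi$ be the corresponding frame.

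The matrices $h_\gamma$ are real, and $h_{-\gamma}=h_\gamma^{\mathsf T}$. Choose distinct points $x_1,\dots,x_{2dm}$ near $0$, and define a lattice operator by $K_{x_a,x_b+\gamma}=(h_\gamma)_{ab}$. It has the frame $\diag(e^{-i\kappa\cdot x_a})\chi$, whose connection differs from that of $\chi$ by $O(\max_a|x_a|)$.
\end{proof}

We now remove positive entries and, in the plane, crossings. The two operations we use are one-particle analogues of the subdivision and crossing gadgets of Oliveira and Terhal \cite{OT}.

\begin{lemma}\label{planar}
Every connection carried by a lattice operator $K_0$ is a limit of connections carried by embedded lattice operators.
\end{lemma}

\begin{proof}
We modify the quadratic form $\sum K_{xy}u_xu_y$ by adding a new vertex $p$ together with a square containing $u_p$. Each operation is performed at once on all lattice translates.

(a) For an edge $xy$ with entry $t$, add
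\[
-\operatorname{sign}(t)\big(u_p\pm\sqrt{|t|}\,(u_x+u_y)\big)^2 .
\]
This deletes $xy$ and creates edges $xp$ and $py$, whose common sign we can choose.

(b) For edges $xx'$ and $yy'$ with entries $t,t'>0$, add
\[
-\big(u_p+\sqrt t\,(u_x+u_{x'})+\sqrt{t'}\,(u_y+u_{y'})\big)^2 .
\]
This deletes both edges. It creates the four sides of the quadrilateral $xyx'y'$ and the four edges from $p$ to its corners, all with negative entries.

Draw the edges of $K_0$ periodically as polygonal arcs in general position. For $d\ge3$ they do not cross. For $d=2$ they have finitely many transversal double points per cell. Using (a) with positive new entries, put a vertex at every corner of the arcs, and four vertices very close to each double point, one on each branch. Apply (b) at each double point, with $p$ the double point itself. Finally bisect every remaining positive edge using (a) with negative new entries. The result is an embedded operator $K$ on $S\cup Z$, where $Z$ is the set of new vertices.

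By construction $K=T^{\mathsf T}(K_0\oplus\sigma)T$. Here $\sigma$ is diagonal with entries $\pm1$, and $T$ is periodic, of finite range, and unipotent triangular in the order in which the vertices were created, with $(Tu)|_S=u|_S$. Therefore $K-z1_S=T^{\mathsf T}((K_0-z)\oplus\sigma)T$. It follows that $K(\kappa)-z1_S$ is invertible whenever $K_0(\kappa)-z$ is, and that the $S$-block of its inverse is $(K_0(\kappa)-z)^{-1}$.

Put $D_n=1_S+n1_Z$. The operators $D_nKD_n$ are embedded, and
\[
(D_nK(\kappa)D_n-z)^{-1}=D_n^{-1}\big(K(\kappa)-z1_S-zn^{-2}1_Z\big)^{-1}D_n^{-1}\longrightarrow(K_0(\kappa)-z)^{-1}\oplus0
\]
uniformly for $\kappa\in\overline{\Omega_\alpha}$ and $|z|=\frac12$. Apply Lemma \ref{stability} with $J$ the inclusion.
\end{proof}

\subsection{Passage to the continuum}

The idea of obtaining a graph operator as the low energy limit of a thickened graph goes back to Colin de Verdi\`ere \cite{CdV}. See \cite{SW} for norm resolvent convergence to tight-binding models in the regime of deep wells. We need convergence for complex quasimomenta, and we prove it directly.

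Let $\rho$ and $q$ be bounded, real and periodic, with $\inf\rho>0$. Define
\[
H_{\rho,q}(\kappa)=\rho^{-1/2}(-i\nabla+\kappa)\cdot\rho\,(-i\nabla+\kappa)\rho^{-1/2}+q
\]
on $\Hf$ through its sectorial form, with form domain $\rho^{1/2}W^{1,2}(\R^d/\Z^d)$. This is a holomorphic family with compact resolvent. If $\rho$ is smooth, it is the fiber of \eqref{H} with
\begin{equation}\label{potential}
V_\Gamma=q+\rho^{-1/2}\Delta\rho^{1/2}.
\end{equation}

\begin{lemma}\label{continuum}
Every connection carried by an embedded lattice operator $K$ is a limit of connections carried by families $\eps^{-1}H_{\rho,q}$ with $\eps>0$ and with $\rho$ and $q$ smooth.
\end{lemma}

\begin{proof}
\emph{Step 1: the coefficients.} Around the vertices $x$ take balls $D_x$ of equal volume $\mu$, so small that their closures are disjoint and meet only the edges ending at their centers. Let $D$ be their union. For each edge $e$, let $T_e$ be a thin tubular neighborhood of $e$ with $\overline D$ removed. If the tubes are thin enough, their closures are disjoint, each touches exactly two balls, and balls and tubes together form a periodic Lipschitz open set $O$.

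Choose a smooth map $X:\R^d\to\R^d$ that is constant on each $D_x$ and such that $X(y)-y$ is periodic. Put $\theta=\im\kappa\cdot X$, and fix $M\ge1+\sup|\nabla\theta|^2$, where the supremum includes all $\kappa\in\overline{\Omega_\alpha}$.

For $e=xy$ let $a_e(u,v)=\int_{T_e}(\nabla u\cdot\nabla\bar v+Mu\bar v)$. Let $\psi_{e,x}$ minimize $a_e(u,u)$ among the functions equal to $1$ on $\de T_e\cap\de D_x$ and to $0$ on $\de T_e\cap\de D_y$. We claim that
\[
a_e(\psi_{e,x},\psi_{e,y})<0 .
\]
Indeed, $|\psi_{e,x}-\psi_{e,y}|$ has the same values at both ends as the minimizer $\psi_{e,x}+\psi_{e,y}$. It vanishes somewhere in the connected set $T_e$, so by the strong maximum principle it is not that minimizer. Hence $\psi_{e,x}-\psi_{e,y}$ has strictly larger energy than $\psi_{e,x}+\psi_{e,y}$, which is the claim.

Since $K_{xy}<0$, we can define $c_e>0$ and $W_x\in\R$ by
\begin{equation}\label{matching}
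c_e\,a_e(\psi_{e,x},\psi_{e,y})=\mu K_{xy},\qquad\sum_{e\ni x}c_e\,a_e(\psi_{e,x},\psi_{e,x})+\mu W_x=\mu K_{xx}.
\end{equation}
For $0<\eps\le1$ let $\cL_\eps=\eps^{-1}H_{\rho,q}$, where
\[
(\rho,q)=(1,\eps W_x)\ \text{ on }D_x,\qquad(\rho,q)=(\eps c_e,M)\ \text{ on }T_e,\qquad(\rho,q)=(\eps^2,M)\ \text{ outside }O .
\]
Define $J(\kappa)\xi$ to be $\mu^{-1/2}e^{-i\kappa\cdot(y-x)}\xi_x$ for $y\in D_x$, and zero outside $D$. Then $J^\sharp J=1$. Also $J^\sharp\nabla J=0$, because $x$ is the barycenter of $D_x$. Fix $\Lambda\ge1+\max|W_x|$ so large that $K(\kappa)+\Lambda$ is invertible on $\overline{\Omega_\alpha}$. We prove \eqref{resconv} for $\cL_\eps$ and $K$ at $z_0=-\Lambda$.

\emph{Step 2: a uniform bound.} Write the unknown in $(\cL_\eps(\kappa)+\Lambda)g=f$ as $g=e^{-i\kappa\cdot y}\rho^{1/2}u$. Then $u(y+\gamma)=e^{i\kappa\cdot\gamma}u(y)$, and
\begin{equation}\label{weak}
-\eps^{-1}\dive(\rho\nabla u)+(\eps^{-1}q+\Lambda)\rho u=\rho^{1/2}e^{i\kappa\cdot y}f\qquad\text{in }\R^d .
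\end{equation}
Multiply by $e^{2\theta}\bar u$, which makes all terms periodic, and integrate over $Y$. With $\tilde u=e^\theta u$ we have
\[
\re\big(\nabla u\cdot\nabla(e^{2\theta}\bar u)\big)=|\nabla\tilde u|^2-|\nabla\theta|^2|\tilde u|^2 ,
\]
and $\nabla\theta=0$ on $D$. By the choice of $M$ and $\Lambda$ we obtain
\begin{equation}\label{apriori}
\int_{Y\cap D}\big(\eps^{-1}|\nabla u|^2+|u|^2\big)+\eps^{-1}\int_{Y\setminus D}\rho\,\big(|\nabla u|^2+|u|^2\big)\le C\|f\|^2 ,
\end{equation}
first for $\tilde u$ and then for $u$, with $C$ independent of $\eps$ and of $\kappa\in\overline{\Omega_\alpha}$. In particular $\cL_\eps(\kappa)+\Lambda$ is injective, hence invertible.

\emph{Step 3: the limit.} Let $\eps_n\to0$, $\kappa_n\to\kappa$ and $f_n\rightharpoonup f$. By \eqref{apriori}, a subsequence of $u_n$ converges to a function $u$ on bounded parts of $O$, weakly in $W^{1,2}$ and strongly in $L^2$. The limit equals a constant $u_x$ on each $D_x$. Moreover $g_n\to e^{-i\kappa\cdot y}u1_D$ strongly in $\Hf$.

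Test \eqref{weak} with a compactly supported $v\in W^{1,2}(\R^d)$ that equals a constant $v_x$ on each $D_x$. By \eqref{apriori}, the complement of $O$ contributes at most $C\eps_n^{1/2}$. In the limit,
\[
\sum_ec_e\,a_e(u,v)+\mu\sum_x(W_x+\Lambda)u_x\bar v_x=\sum_x\bar v_x\int_{D_x}e^{i\kappa\cdot y}f .
\]
Since $O$ is Lipschitz, $v$ can be prescribed freely on the tubes, subject to its values at their ends. Taking all $v_x=0$ gives $u=u_x\psi_{e,x}+u_y\psi_{e,y}$ on $T_e$. By \eqref{matching} the identity then reads $\mu((K+\Lambda)u)_x=\int_{D_x}e^{i\kappa\cdot y}f$. This says that
\[
g_n\to J(\kappa)(K(\kappa)+\Lambda)^{-1}J^\sharp(\kappa)f\qquad\text{strongly}.
\]
The sequences were arbitrary, and the limit operator has finite rank and is continuous in $\kappa$. Hence \eqref{resconv} holds in norm, uniformly in $\kappa$, and Lemma \ref{stability} applies.

\emph{Step 4: smoothing.} Fix a small $\eps$, and let $\rho_n$ and $q_n$ be mollifications of $\rho$ and $q$. They converge boundedly almost everywhere, and $\rho_n\ge\inf\rho$. For a new, sufficiently large $\Lambda$, the solutions of \eqref{weak} with these coefficients satisfy $\|u_n\|_{W^{1,2}(Y)}\le C\|f\|$, uniformly in $n$ and $\kappa$. If $\kappa_n\to\kappa$ and $f_n\rightharpoonup f$, every weak limit of $u_n$ solves the equation with coefficients $\rho$ and $q$, and the convergence is strong in $L^2(Y)$ by Rellich's theorem. As in Step 3, this gives \eqref{resconv}, now with $J=1$. A last application of Lemma \ref{stability} completes the proof.
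\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Apply Lemmas \ref{NRlemma}, \ref{planar} and \ref{continuum} with $\alpha=n+1$. We obtain $\eps>0$ and a smooth potential \eqref{potential} such that $\eps^{-1}H(\kappa)$ carries a connection within $1/n$ of $A$ on $\Omega_n$. For real $k$, the operator $H(k)$ has exactly $m$ eigenvalues in $(-\eps/2,\eps/2)$ and none at $\pm\eps/2$. By continuity and compactness they form an isolated family of bands.
\end{proof}

\section{Singularities of minimizing gauges}

\subsection{Real singularities in dimension at least four}

\begin{proposition}\label{realsing}
Let $d\ge4$ and $m\ge2$. There are a smooth periodic potential and an isolated family of $m$ bands, with a real-analytic Bloch frame, such that every maximally localized system satisfies
\[
\liminf_{R\to\infty}R^4\sum_a\int_{|x|>R}|w_a|^2\,dx>0 .
\]
\end{proposition}

\begin{proof}
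\emph{Step 1: the model.} Put $z_1=\cos k_1+i\sin k_2$ and $z_2=\cos k_3+i\sin k_4$, and
\[
g(k)=\frac1{\sqrt{|z_1|^2+|z_2|^2}}\begin{pmatrix}z_1&-\bar z_2\\ z_2&\bar z_1\end{pmatrix}\oplus1_{m-2}.
\]
The zeros of $(z_1,z_2)$ in $\T^*_4$ are nondegenerate. So $g$ is smooth outside a finite union $\Sigma$ of tori of codimension four, with $|\nabla g|\le C/\dist(\cdot,\Sigma)$, and $g\in W^{1,2}(\Base;\Un)$. Let $\mathcal S\subset\T_4^*$ be a small $3$-sphere around one of the zeros. Then $g|_{\mathcal S}$ has degree $\pm1$ as a map to $\mathcal{SU}(2)$, and so it generates $\pi_3(\Un)=\Z$.

Let $A^\infty=-(\nabla g)g^{-1}\in L^2$. Since $g(-k)=\overline{g(k)}$, each $iA_j^\infty$ is Hermitian with real Fourier coefficients. Mollifying with an even kernel and truncating the Fourier series, we approximate $A^\infty$ by admissible connections, both in $L^2$ and in $C^\infty_{\rm loc}(\Base\setminus\Sigma)$. By Theorem \ref{realization}, there are Berry connections $A^n$ of real-analytic frames of operators \eqref{H} that converge to $A^\infty$ in the same two senses.

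\emph{Step 2: the minimizers inherit the singularity.} Let $(U_n,G^n)$ be any minimizers of $E_{A^n}$ with centers $c_a^n\in Y=[-\frac12,\frac12]^d$. Then
\[
E_{A^n}(U_n,G^n)\le E_{A^n}(g,0)=\fint|A^n-A^\infty|^2\to0 .
\]
Hence $W_n=g^{-1}U_n$ satisfies $\nabla W_n-W_nG^n\to0$ in $L^2$. For its $a$-th column, which has unit norm, this means $\sum_\gamma|\gamma+c_a^n|^2|\hat W_{n,a}(\gamma)|^2\to0$. Since $|\gamma+c|\ge\max(|c|,|\gamma|/2)$ for $c\in Y$, we get $G^n\to0$ and $\nabla W_n\to0$ in $L^2$.

Along a subsequence, therefore, $U_n\to gW$ strongly in $W^{1,2}$, with $W$ a constant unitary matrix. Apply (R2) to $U_ne^{-k\cdot G^n}$ on small balls away from $\Sigma$. On each compact subset of $\Base\setminus\Sigma$, the $U_n$ are eventually smooth and converge uniformly.

The minimizers were arbitrary, so we can fix $n$ with the following property. Every minimizer $U$ of $E_{A^n}$ is smooth near $\mathcal S\times\T^*_{d-4}$, and it is homotopically nontrivial on $\mathcal S\times\{k''\}$ for every $k''\in\T^*_{d-4}$. The trivial symmetries preserve this property.

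\emph{Step 3: the lower bound.} Let $\ph=\chi U$ be a minimizing frame for this operator, with Wannier functions $w$. Take $\eta\in C_0^\infty(\R^d;[0,1])$ equal to $1$ on $B_1$. For $R\ge1$, let $\ph_R$ be the transform of $\eta(x/R)w$, and put $U_R=\chi^*\ph_R$. Then $\ph_R$ is the convolution of the bounded function $\ph$ with a Schwartz kernel of integral one and width $1/R$. So $|\nabla U_R|\le CR$, and $U_R\to U$ uniformly on $\mathcal S\times\T^*_{d-4}$.

The group $\mathrm{GL}(m,\C)$ retracts onto $\Un$. Hence, for large $R$ and every $k''$, the matrix $U_R(\cdot,k'')$ is singular at some point of the ball bounded by $\mathcal S$. A singular matrix has distance at least $1$ from $\Un$. Thus $\dist(U_R(\cdot,k''),\Un)\ge\frac12$ on a four-dimensional ball of radius $c/R$. Integrating over $k''$, we obtain
\[
\sum_a\int_{|x|>R}|w_a|^2\ge\fint|\ph-\ph_R|^2\ge\fint|U-U_R|^2\ge c'R^{-4}.\qedhere
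\]
\end{proof}

\subsection{A criterion for global minimality}

Near a constant diagonal connection with distinct centers, a solution of the Euler-Lagrange equations is automatically the global minimizer.

\begin{lemma}\label{unique}
For every $s\in(0,1)$ there is $\delta=\delta(s,d,m)>0$ with the following property. Let the centers encoded by $G$ have mutual distances at least $s$ in $\R^d/\Z^d$. Let $b$ be a $C^1$ connection with $\sup|b|\le\delta$ and
\begin{equation}\label{bEL}
\sum_j\big(\de_jb_j+[G_j,b_j]\big)=0,\qquad\diag\fint b_j=0 .
\end{equation}
Then $(1,G)$ is the only minimizer of $E_{G+b}$, up to trivial symmetries.
\end{lemma}

\begin{proof}
Norms and scalar products are those of $L^2$ with the averaged measure. Suppose that $E_{G+b}(U,G')\le E_{G+b}(1,G)=\|b\|^2$, and put $DU=\nabla U+GU-UG'$. Since $E_{G+b}(U,G')=\|DU+bU\|^2$, we have $\|DU\|\le2\delta$. In terms of the centers,
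\begin{equation}\label{DU}
\|DU\|^2=\sum_{a,l,\gamma}|\gamma-c_a+c_l'|^2\,|\hat U_{al}(\gamma)|^2,\qquad\sum_{l,\gamma}|\hat U_{al}(\gamma)|^2=1\ \text{ for each }a .
\end{equation}
So each $c_a$ is within $2\delta$ of some $c'_l$ modulo $\Z^d$. If $4\delta<s$, different $a$ give different $l$. After a trivial symmetry we may assume $|c_a'-c_a|\le2\delta$ and $u_a:=\hat U_{aa}(0)\ge0$.

All the weights in \eqref{DU}, except those with $l=a$ and $\gamma=0$, are now at least $s^2/4$. With $W=U-1$, it follows that
\[
\|W\|^2=2\sum_a(1-u_a)\le2\sum_a(1-u_a^2)\le8s^{-2}\|DU\|^2 .
\]
For small $\delta$ this forces $u_a\ge\frac12$, and then \eqref{DU} gives $|G'-G|\le2\|DU\|$.

Next, $DU=\nabla W+[G,W]-(1+W)(G'-G)$. By \eqref{bEL} we get $\ip{DU}{b}=-\ip{W(G'-G)}{b}$. Therefore
\begin{align*}
0\ge\|DU+bU\|^2-\|b\|^2&=\|DU\|^2+2\ip{DU}{bW}-2\ip{W(G'-G)}{b}\\
&\ge(1-C\delta/s)\,\|DU\|^2 .
\end{align*}
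For small $\delta$ we conclude that $DU=0$, hence $U=1$ and $G'=G$.
\end{proof}

\subsection{Complex poles in dimension at least two}

Fix centers $c_1=-\frac14e_2$ and $c_2=\frac14e_2$, and further points $c_3,\dots,c_m$, all distinct modulo $\Z^d$. Let $G$ encode these centers, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $0<t<1$ put
\begin{equation}\label{U0}
z=e^{ik_1},\qquad\Theta=\frac{1-tz}{1-t/z},\qquad U_0=\Big(\frac{\Theta+\Theta^{-1}}2+\frac{\Theta-\Theta^{-1}}2\,\sigma_1\Big)\oplus1_{m-2}.
\end{equation}
For real $k_1$ we have $\Theta=e^{i\vartheta}$ with $\vartheta$ real and periodic, and $U_0=e^{i\vartheta\sigma_1}\oplus1$ is unitary. As functions of complex $k_1$, both $U_0$ and $U_0^{-1}$ are meromorphic. Their poles are simple and lie at $\pm i\beta_0+2\pi\Z$, where $\beta_0=\log(1/t)$.

\begin{lemma}\label{model}
For small $t$ there is an admissible connection $A$, depending only on $k_1$, such that $(U_0,G)$ solves \eqref{EL} and $b=A^{U_0}-G$ satisfies $\sum_\gamma(1+|\gamma|)|\hat b(\gamma)|=O(t)$.
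\end{lemma}

\begin{proof}
We take $A$ block diagonal and equal to $G$ on the last $m-2$ coordinates. It remains to treat $m=2$, where $G_2=\frac i4\sigma_3$ and $G_j=0$ for $j\ne2$. Put
\[
f(z)=\frac{tz}{(1-tz)^2},\qquad\ell(z)=\frac14+\lambda_1t\,(z+z^{-1})+\lambda_2t^2(z^2+z^{-2}).
\]
We choose $\lambda_1,\lambda_2\in\R$ so that $\ell-4f$ has a double zero at $z=t$. The conditions are
\[
(1+t^2)\lambda_1+(1+t^4)\lambda_2=-\tfrac14+4f(t),\qquad(1-t^2)\lambda_1+2(1-t^4)\lambda_2=-4tf'(t).
\]
Both $f(t)$ and $tf'(t)$ are $O(t^2)$. So for small $t$ there is a unique solution, and it tends to $(-\frac12,\frac14)$ as $t\to0$.

The factor $\Theta^2=z^2(1-tz)^2(z-t)^{-2}$ has a double pole at the double zero of $\ell-4f$, and a double zero at the double pole of $f$. Hence
\[
h(z)=\big(\ell(z)-4f(z)\big)\Theta^2
\]
is a Laurent polynomial with real coefficients. The matrices $N_\pm=\frac12(\sigma_3\mp i\sigma_2)$ are real and transposes of each other, so
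\[
A_2=i\big(h(z)N_++h(1/z)N_-\big),\qquad A_j=0\quad(j\ne2)
\]
defines an admissible connection.

From $[\sigma_1,N_\pm]=\pm2N_\pm$ we get $U_0^{-1}N_\pm U_0=\Theta^{\mp2}N_\pm$. Also $\Theta(1/z)=\Theta(z)^{-1}$. Therefore
\[
A_1^{U_0}=i\vartheta'\sigma_1,\qquad A_2^{U_0}=i(p\,\sigma_3+q\,\sigma_2),
\]
where
\[
p=\ell(z)-2f(z)-2f(1/z),\qquad iq=-2\big(f(z)-f(1/z)\big).
\]
Differentiating $i\vartheta=\log(1-tz)-\log(1-t/z)$ twice in $k_1$ gives $i\vartheta''=f(z)-f(1/z)$. Thus $q=-2\vartheta''$, and
\[
\de_1A_1^{U_0}+[G_2,A_2^{U_0}]=i\big(\vartheta''+\tfrac12q\big)\sigma_1=0 .
\]
The mean of $p$ is $\frac14$, so the second equation in \eqref{EL} holds as well. The bound on $b$ can be read off from the formulas.
\end{proof}

By Lemma \ref{unique}, for small $t$ the gauge $U_0$ minimizes $E_A$, and it has poles although $A$ is entire. We must show that this persists for the approximations given by Theorem \ref{realization}. Convergence of the minimizers on the real torus would not be enough, since a limit of entire functions may have poles off the real axis.

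\begin{proposition}\label{poles}
Let $d\ge2$ and $m\ge2$. There are an admissible $A$ and a number $\beta_1<\infty$ with the following property. Let $A^n$ be periodic connections, holomorphic in $\Omega_n$ and $\un$-valued on $\R^d$, that converge to $A$ uniformly on every strip. Then for large $n$ no minimizer of $E_{A^n}$ extends holomorphically to $\Omega_{\beta_1}$.
\end{proposition}

\begin{proof}
We take $A$ from Lemma \ref{model}, and write $k=(k_1,k')$ and $\gamma=(\gamma_1,\eta)$ with $\eta\in\Z^{d-1}$.

\emph{Step 1: locating the minimizers.} For $L>0$ and $l=0,1,2$, let $\mathcal A_l$ be the Banach algebra with norm
\[
\|u\|_l=\sum_\gamma(1+|\gamma|)^le^{L|\eta|}|\hat u(\gamma)| .
\]
Let $\mathcal X_l\subset\mathcal A_l$ be the real subspace of $\un$-valued $\xi$ with $\diag\fint\xi=0$. For $\xi\in\mathcal X_2$ and a connection $A'$ with components in $\mathcal A_1$, put $\tilde A=(A')^{\exp\xi}$ and
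\[
\Phi(\xi,A')=\sum_j\Big(\de_j\tilde A_j+\Big[\diag\fint\tilde A_j,\ \tilde A_j\Big]\Big)\in\mathcal X_0 .
\]
The map $\Phi$ is smooth, and $\Phi(0,G+b)=0$. Its derivative in $\xi$ at this point differs from $\sum_j(\de_j+\ad G_j)^2$ by an operator of norm $O(\|b\|_1)=O(t)$. This bound is uniform in $L$, because $b$ depends only on $k_1$.

The operator $\sum_j(\de_j+\ad G_j)^2$ multiplies $\hat\xi_{al}(\gamma)$ by $-|\gamma-c_a+c_l|^2$. The centers are distinct modulo $\Z^d$, so it is an isomorphism $\mathcal X_2\to\mathcal X_0$, with inverse bounded independently of $L$. Let $2s$ be the least distance between the centers in $\R^d/\Z^d$, and let $\delta$ be given by Lemma \ref{unique}. We now fix $t$ so small that the derivative of $\Phi$ is invertible for every $L$, and that $\sup|b|\le\delta/2$.

Let $\mathcal C$ be the boundary of the rectangle $[-\pi,\pi]+i[0,\beta_0+1]$. We take $L$ to be its length and set $\beta_1=L+1$.

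We have $(A^n)^{U_0}=G+b+U_0^{-1}(A^n-A)U_0\to G+b$ in $\mathcal A_1$. The implicit function theorem gives $\xi_n\to0$ in $\mathcal X_2$ and $G^n\to G$ such that $U_n=U_0e^{\xi_n}$ and $G^n$ solve \eqref{EL} for $A^n$. For large $n$, Lemma \ref{unique} applies to $G^n$ and $(A^n)^{U_n}-G^n$. So $(U_n,G^n)$ is the only minimizer of $E_{A^n}$ up to trivial symmetries. These symmetries do not affect holomorphic extendability.

\emph{Step 2: going around the pole.} Suppose that infinitely many $U_n$ extend holomorphically to $\Omega_{\beta_1}$, and restrict to them. The identities $U_n^\sharp U_n=1$ and \eqref{semilinear} extend to the strip.

Let $\zeta(\tau)$, $0\le\tau\le L$, parametrize $\mathcal C$ by arc length, with $\zeta(0)=0$. Put $\langle\eta\rangle=1+|\eta|$. For a function $u=\sum_\eta u_\eta(k_1)e^{i\eta\cdot k'}$ define
\[
|u|_\tau=\sum_\eta e^{(L-\tau)\langle\eta\rangle}|u_\eta(\zeta(\tau))| .
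\]
These quantities are submultiplicative. The weight decreases along the contour, as in the usual proofs of the Cauchy-Kovalevskaya theorem. With $W=U_n-U_0$, set
\[
y_\eta(\tau)=\langle\eta\rangle|W_\eta(\zeta(\tau))|+|W'_\eta(\zeta(\tau))|,\qquad N_n(\tau)=\sum_\eta e^{(L-\tau)\langle\eta\rangle}y_\eta(\tau).
\]
Since $\beta_1>L>\beta_0+1$, the series converges uniformly, and $N_n$ is continuous. By Step 1, $N_n(0)\le C\|U_n-U_0\|_1\to0$.

Subtracting the equations \eqref{semilinear} for $U_n$ and $U_0$ gives $W_\eta''=|\eta|^2W_\eta+R_\eta$, where $R$ is the difference of the two right-hand sides. The functions $U_0$, $U_0^{-1}$ and $U_0'$ are bounded on $\mathcal C$ and do not depend on $k'$. Expanding $U_n^{-1}$ in a Neumann series, we find $c_0,C>0$, independent of $n$ and $\tau$, such that
\[
|R|_\tau\le C\big(N_n(\tau)+\eps_n\big)\qquad\text{whenever }N_n(\tau)\le c_0 .
\]
Here $\eps_n=|G^n-G|+\sup_\tau\big(|A^n-A|_\tau+|\nabla A^n-\nabla A|_\tau\big)$, which tends to $0$.

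The differential equation for $W_\eta$ gives $dy_\eta/d\tau\le\langle\eta\rangle y_\eta+|R_\eta|$ almost everywhere. The first term is cancelled by the derivative of the weight. Thus
\[
N_n(\tau)\le N_n(0)+C\int_0^\tau\big(N_n+\eps_n\big)
\]
as long as $N_n\le c_0$. By Gronwall's inequality and continuity, $\sup_{[0,L]}N_n\to0$.

In particular $U_n(\cdot,0)\to U_0$ uniformly on $\mathcal C$. Cauchy's theorem gives $\oint_{\mathcal C}U_n(\zeta,0)\,d\zeta=0$. But $\mathcal C$ encloses exactly one pole of $U_0$, and this pole is simple, so $\oint_{\mathcal C}U_0\,d\zeta\ne0$. This is a contradiction.
\end{proof}

\section{Sharp decay of maximally localized Wannier functions}

We can now state and prove the two main results.

\begin{theorem}\label{main}
Let $d\ge1$ and $m\ge1$, and consider an isolated family of $m$ Bloch bands of \eqref{H}. Then maximally localized composite Wannier functions exist. There are constants $C,\beta>0$, depending only on the family of bands, such that every maximally localized system $w$, with centers $c_a$, has the following properties.
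\begin{enumerate}
\item[(i)] For all $R>0$,
\[
\sum_{a=1}^m\int_{|x-c_a|>R}|w_a(x)|^2\,dx\le CR^{-4}.
\]
\item[(ii)] If $d\le3$, then $\displaystyle\sum_{a=1}^m\int e^{2\beta|x-c_a|}|w_a(x)|^2\,dx\le C$.
\item[(iii)] If $d=1$ or $m=1$, and $P$ is holomorphic in $\Omega_\alpha$, then $e^{\beta'|x|}w_a\in L^2(\R^d)$ for all $a$ and all $\beta'<\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Existence is Proposition \ref{existence}. By the trivial symmetries we may assume $c_a\in Y$. Parts (ii) and (iii) then follow from Propositions \ref{analytic} and \ref{linear}, together with \eqref{PW}.

For (i), cover $Y^*$ by finitely many small balls whose doubles carry smooth frames. The maps \eqref{localgauge} have energies bounded independently of the minimizer, so Proposition \ref{volume} applies to them after a dilation. It provides a measurable function $r:Y^*\to[0,1]$ such that
\[
|\{r<s\}|\le Cs^4\quad\text{for all }s>0,\qquad|\nabla^3\ph|\le Cr(k)^{-3}\quad\text{on }B_{r(k)}(k).
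\]
Let $\delta_h\ph=\ph(\cdot+h)-\ph$. Using the derivative bound where $r(k)>3|h|$, and $|\ph|=\sqrt m$ elsewhere, we get $|\delta_h^3\ph(k)|\le C\min\{1,|h|^3r(k)^{-3}\}$. Summing over the dyadic level sets of $r$,
\[
\sum_a\int|e^{-ih\cdot x}-1|^6|w_a|^2\,dx=\fint|\delta_h^3\ph|^2\le C|h|^4+C\sum_{l\ge0}2^{-6l}\big(2^{l+1}|h|\big)^4\le C|h|^4 .
\]
Now average over $|h|\le1/R$. For $|x|\ge R$, the average of $|e^{-ih\cdot x}-1|^6$ is bounded below by a positive constant depending only on $d$. Hence $\sum_a\int_{|x|>R}|w_a|^2\le CR^{-4}$. Since the centers are bounded and the $w_a$ are normalized, (i) follows.
\end{proof}

Neither (ii) nor (iii) holds for any further pair $(d,m)$, and the exponent in (i) cannot be raised.

\begin{theorem}\label{sharp}
Let $\Gamma=\Z^d$ and $m\ge2$.
\begin{enumerate}
\item[(a)] Let $d\ge2$. There is $\beta_*=\beta_*(d,m)<\infty$ with the following property. For every $\alpha>0$ there are a real $V_\Gamma\in C^\infty(\R^d/\Z^d)$ and an isolated family of $m$ bands such that $P$ is holomorphic in $\Omega_\alpha$ and some system of composite Wannier functions satisfies $e^{\alpha|x|}\tilde w_a\in L^2$ for all $a$, while every maximally localized system satisfies
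\[
\sum_{a=1}^m\int e^{2\beta_*|x|}|w_a(x)|^2\,dx=\infty .
\]
\item[(b)] Let $d\ge4$. There are a real $V_\Gamma\in C^\infty(\R^d/\Z^d)$ and an isolated family of $m$ bands that admits exponentially localized composite Wannier functions, while every maximally localized system satisfies
\[
cR^{-4}\le\sum_{a=1}^m\int_{|x|>R}|w_a(x)|^2\,dx\le CR^{-4}
\]
for some $c,C>0$ and all large $R$. In particular its fourth moment is infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Take $A$ and $\beta_1$ from Proposition \ref{poles}, and put $\beta_*=\sqrt d\,\beta_1$. Let $V_n$ and $\chi_n$ be given by Theorem \ref{realization}. Choose $n>\max(\alpha,\beta_1)$ so large that the conclusion of Proposition \ref{poles} holds for $A^n=\chi_n^\sharp\nabla\chi_n$. The projector $\chi_n\chi_n^\sharp$ is holomorphic in $\Omega_n$, and by \eqref{PW} the Wannier functions of $\chi_n$ decay at rate $\alpha$.

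Suppose a maximally localized system had $e^{\beta_*|x|}w\in L^2$. Its frame $\ph$ would be holomorphic in $\Omega_{\beta_1}$, and so would the minimizer $\chi_n^\sharp\ph$ of $E_{A^n}$. This contradicts Proposition \ref{poles}.

(b) Combine Proposition \ref{realsing}, estimate \eqref{PW} and Theorem \ref{main}(i).
\end{proof}

\begin{remark}[\textbf{Scope of the examples}]
The potentials in Theorem \ref{sharp} come from a high contrast limit, and the bands need not be the lowest ones. We make no claim about the lowest bands, or about the potentials of particular materials.
\end{remark}

\appendix
\section{Harmonic cones in $\Un$}

The following statement was proved in \cite{SU2} for $\mathcal{SU}(2)$ and in \cite{PP} for $m\le3$. For all $m$ it is due to Krantz \cite{Kr1,Kr2}. The proof in \cite{Kr2} uses Grothendieck's splitting of holomorphic bundles over $S^2$. Here we test the second variation with the potential of the conserved current of the map, a classical object in the regularity theory \cite{He}. The separation of the radial variable is that of \cite{SU2}.

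\begin{proposition}\label{liouville}
Let $v\in W^{1,2}_{\rm loc}(\R^3;\Un)$ be a local minimizer of the Dirichlet integral that is homogeneous of degree zero. Then $v$ is constant.
\end{proposition}

\begin{proof}
The restriction $\omega$ of $v$ to $S^2$ is weakly harmonic, hence smooth \cite{He}. The form $a=\omega^{-1}d\omega$ satisfies $d{*a}=0$ and $da+a\wedge a=0$. Since $S^2$ is simply connected, $a=*d\xi$ for a smooth $\xi:S^2\to\un$ of mean zero. In oriented conformal coordinates $a_1=-\de_2\xi$ and $a_2=\de_1\xi$, and the second equation becomes
\[
(\de_1^2+\de_2^2)\xi+[\de_1\xi,\de_2\xi]=0 .
\]
Pairing with $\xi$ gives $\int_{S^2}|d\xi|^2=I$, where $I$ is the integral of the globally defined two-form $\ip{\xi}{[\de_1\xi,\de_2\xi]}\,dx_1\wedge dx_2$. The trilinear form $\ip{\cdot}{[\cdot,\cdot]}$ on $\un$ is alternating, so $\int_{S^2}\ip{a}{[\xi,d\xi]}=-2I$. The first nonzero eigenvalue of $-\Delta_{S^2}$ is $2$, and therefore
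\[
Q:=\int_{S^2}\big(|d\xi|^2+\ip{a}{[\xi,d\xi]}\big)=-\int_{S^2}|d\xi|^2\le-2\int_{S^2}|\xi|^2 .
\]

For a smooth $\un$-valued $\psi$ compactly supported in $\R^3\setminus\{0\}$, the coefficient of $t^2$ in the energy of $ve^{t\psi}$ is $\int(|d\psi|^2+\ip{v^{-1}dv}{[\psi,d\psi]})$. By minimality it is nonnegative. Taking $\psi=\eta(|k|)\,\xi(k/|k|)$ with $\eta\in C_0^\infty(0,\infty)$, we obtain
\[
0\le\int_0^\infty r^2\eta'^2\,dr\int_{S^2}|\xi|^2+Q\int_0^\infty\eta^2\,dr\le\int_0^\infty\big(r^2\eta'^2-2\eta^2\big)\,dr\int_{S^2}|\xi|^2 .
\]
The infimum of $\int r^2\eta'^2/\int\eta^2$ is the Hardy constant $\frac14$, which is less than $2$. Hence $\xi=0$, and $\omega$ is constant.
\end{proof}

\begin{thebibliography}{MPPT9}

\bibitem[BTY]{BTY} \textsc{Becker, S.; Tao, Z.; Yang, M.}: Wannier decay and the Thouless conjecture, arXiv:2505.01999; On optimal Wannier decay in dimension three, arXiv:2610.19195.

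\bibitem[BPCM]{BPCM} \textsc{Brouder, Ch.; Panati, G.; Calandra, M.; Mourougane, Ch.; Marzari, N.}: Exponential localization of Wannier functions in insulators. {\it Phys. Rev. Lett.} {\bf 98} (2007), 046402.

\bibitem[ChN]{ChN} \textsc{Cheeger, J.; Naber, A.}: Quantitative stratification and the regularity of harmonic maps and minimal currents. {\it Comm. Pure Appl. Math.} {\bf 66} (2013), 965--990.

\bibitem[Cl]{Cl} \textsc{des Cloizeaux, J.}: Analytical properties of $n$-dimensional energy bands and Wannier functions. {\it Phys. Rev.} {\bf 135} (1964), A698--A707.

\bibitem[CdV]{CdV} \textsc{Colin de Verdi\`ere, Y.}: Construction de laplaciens dont une partie finie du spectre est donn\'ee. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 20} (1987), 599--615.

\bibitem[CNN]{CNN} \textsc{Cornean, H.D.; Nenciu, A.; Nenciu, G.}: Optimally localized Wannier functions for quasi one-dimensional nonperiodic insulators. {\it J. Phys. A} {\bf 41} (2008), 125202.

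\bibitem[HL]{HL} \textsc{Hang, F.; Lin, F.H.}: Topology of Sobolev mappings, II. {\it Acta Math.} {\bf 191} (2003), 55--107.

\bibitem[He]{He} \textsc{H\'elein, F.}: Harmonic maps, conservation laws and moving frames. Second edition, Cambridge University Press, 2002.

\bibitem[Ko]{Ko} \textsc{Kohn, W.}: Analytic properties of Bloch waves and Wannier functions. {\it Phys. Rev.} {\bf 115} (1959), 809--821.

\bibitem[Kr1]{Kr1} \textsc{Krantz, J.}: Partial regularity of stable stationary harmonic maps into certain Lie groups. arXiv:2605.03809.

\bibitem[Kr2]{Kr2} \textsc{Krantz, J.}: Partial regularity of stable stationary harmonic maps into compact Lie groups. arXiv:2609.35731.

\bibitem[Lu]{Lu} \textsc{Luckhaus, S.}: Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. {\it Indiana Univ. Math. J.} {\bf 37} (1988), 349--367.

\bibitem[MaVa]{MaVa} \textsc{Marzari, N.; Vanderbilt, D.}: Maximally localized generalized Wannier functions for composite energy bands. {\it Phys. Rev. B} {\bf 56} (1997), 12847--12865.

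\bibitem[MPPT]{MPPT} \textsc{Monaco, D.; Panati, G.; Pisante, A.; Teufel, S.}: Optimal decay of Wannier functions in Chern and quantum Hall insulators. {\it Comm. Math. Phys.} {\bf 359} (2018), 61--100.

\bibitem[MR]{MR} \textsc{Monaco, D.; Roussign\'e, T.}: Topology vs localization in synthetic dimensions. arXiv:2210.04809.

\bibitem[NV]{NV} \textsc{Naber, A.; Valtorta, D.}: Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. {\it Ann. of Math.} {\bf 185} (2017), 131--227.

\bibitem[NR]{NR} \textsc{Narasimhan, M.S.; Ramanan, S.}: Existence of universal connections. {\it Amer. J. Math.} {\bf 83} (1961), 563--572.

\bibitem[Ne]{Ne} \textsc{Nenciu, G.}: Existence of the exponentially localised Wannier functions. {\it Comm. Math. Phys.} {\bf 91} (1983), 81--85.

\bibitem[OT]{OT} \textsc{Oliveira, R.; Terhal, B.M.}: The complexity of quantum spin systems on a two-dimensional square lattice. {\it Quantum Inf. Comput.} {\bf 8} (2008), 900--924.

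\bibitem[Pa]{Pa} \textsc{Panati, G.}: Triviality of Bloch and Bloch-Dirac bundles. {\it Ann. Henri Poincar\'e} {\bf 8} (2007), 995--1011.

\bibitem[PP]{PP} \textsc{Panati, G.; Pisante, A.}: Bloch bundles, Marzari-Vanderbilt functional and maximally localized Wannier functions. {\it Comm. Math. Phys.} {\bf 322} (2013), 835--875; arXiv:1112.6197.

\bibitem[SU1]{SU1} \textsc{Schoen, R.; Uhlenbeck, K.}: A regularity theory for harmonic maps. {\it J. Differential Geom.} {\bf 17} (1982), 307--335.

\bibitem[SU2]{SU2} \textsc{Schoen, R.; Uhlenbeck, K.}: Regularity of minimizing harmonic maps into the sphere. {\it Invent. Math.} {\bf 78} (1984), 89--100.

\bibitem[SW]{SW} \textsc{Shapiro, J.; Weinstein, M.I.}: Tight-binding reduction and topological equivalence in strong magnetic fields. arXiv:2010.12097.

\bibitem[Wa]{Wa} \textsc{Wang, Y.}: Sharp estimate of global Coulomb gauge. arXiv:1808.01685.

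\end{thebibliography}
\end{document}
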